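\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,float,geometry,tikz,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Hall}{\mathbf{H}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\orb}{\mathfrak{s}}
\newcommand{\unr}{\mathfrak{X}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Seg}{\mathrm{Seg}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\ren}{\mathrm{ren}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
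\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title{The Hall algebra of the Fargues-Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hall algebra of vector bundles on the Fargues-Fontaine curve of a $p$-adic field. It is the enveloping algebra of an explicit loop algebra, and it contains half of a specialization of the elliptic Hall algebra.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Vector bundles on the \emph{Fargues-Fontaine curve} \cite{FF} link $p$-adic Hodge theory to the representation theory of $p$-adic groups. Fargues-Scholze \cite{FS} formulate the local Langlands correspondence for $\GL_n$ through the category $\D(\Bun_n)$ of $\ell$-adic sheaves on the stack of these bundles. Extensions of bundles act on such sheaves by the geometric Eisenstein functors, developed by Ansch\"utz-Le Bras \cite{AL}, Hamann \cite{Ham}, Hamann-Imai \cite{HI} and Hamann-Hansen-Scholze \cite{HHS}. These functors are at the center of the approach of Hansen-Mann \cite{HM} to the categorical local Langlands conjecture.

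Following \cite{BFH} and \cite{Ho1}, the work of Hong \cite{Ho2} and Chen-Tong \cite{CT} decides which bundles are extensions of two given ones. The present article takes up the problem of \emph{counting} the extensions. For a curve over a finite field the counts are the structure constants of the Hall algebra, whose study leads to a quantum loop algebra for the projective line (Kapranov \cite{Kap}) and to the elliptic Hall algebra in genus one (Burban-Schiffmann \cite{BS}). On the Fargues-Fontaine curve the exact sequences with three given terms form a diamond with actions of three $p$-adic groups, so the counts must be replaced by traces on its cohomology. We compute the resulting algebra in all ranks and for all smooth representations of these groups.

The statements require some notation. Let $E$ be a finite extension of $\Q_p$ with residue field $\mathbb{F}_q$ and Weil group $W_E$. We use coefficients in $\overline{\Q}_\ell$ with $\ell \neq p$. The \emph{Hall algebra} is the Hochschild homology of the categories of compact sheaves,
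\[ \Hall := \bigoplus_{n \geq 0} \HH_*\big(\D(\Bun_n)^\omega\big),\]
with the product induced by the Eisenstein functors. It has one summand $\Hall_\Vcal$ for each vector bundle $\Vcal$. In homological degree zero, $\Hall_\Vcal$ is the cocenter of the Hecke algebra of the reductive quotient of $\Aut(\Vcal)$. The role of the Hall numbers is played by the components
\[ c_{\Dcal,\Fcal}^{\Ecal} : \Hall_\Dcal \otimes \Hall_\Fcal \longrightarrow \Hall_\Ecal \]
of the product. They record the equivariant Euler characteristics of the space of short exact sequences $0 \to \Dcal \to \Ecal \to \Fcal \to 0$.

On the algebraic side, let $\Seg_n$ be the set of Zelevinsky segments of rank $n$. It parametrizes the discrete series of every inner form of $\GL_n(E)$, and unramified twisting makes it a disjoint union of copies of $\mathbb{G}_m$. Concatenation of segments defines an associative product on the space of differential forms $\nil := \bigoplus_{n \geq 1} \Omega(\Seg_n)$, and we give $\nil$ the supercommutator bracket. Each $\alpha \in \Omega(\Seg_n)$ defines a class $P_d(\alpha)$ on the semistable bundle of rank $n$ and degree $d$, whose trace is $\alpha$ on the discrete series and zero on properly induced representations.

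\begin{theorem}\label{main intro}
The assignment $\alpha z^d \mapsto P_d(\alpha)$ extends to an isomorphism of algebras
\[ U\big(\nil[z, z^{-1}]\big) \xrightarrow{\ \sim\ } \Hall. \]
The standard Hecke operator, composed with an element $\gamma \in W_E$, acts as the derivation $\alpha z^d \mapsto t_\gamma \alpha z^{d+1}$, where $t_\gamma$ is the trace of $\gamma$ on the (suitably normalized) Langlands parameter of a segment.
\end{theorem}

\begin{theorem}\label{elliptic intro}
There are explicit elements $w_x \in \Hall$, indexed by $x \in \Z_{>0} \times \Z$, which generate a subalgebra with the defining relations
\[ [w_x, w_y] = \big(q^{\det(x,y)/2} - q^{-\det(x,y)/2}\big)\, w_{x+y}. \]
This subalgebra is generated by classes on line bundles. It is the positive rank half of the Morton-Samuelson specialization of the elliptic Hall algebra.
\end{theorem}

\begin{theorem}\label{support intro}
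Let $\Dcal$, $\Ecal$ and $\Fcal$ be vector bundles, and write $\Ecal \simeq \bigoplus_\lambda \Ecal^\lambda$ with $\Ecal^\lambda$ semistable of slope $\lambda$. The map $c_{\Dcal,\Fcal}^\Ecal$ is nonzero if and only if there are decompositions $\Dcal \simeq \bigoplus_\lambda \Dcal_\lambda$ and $\Fcal \simeq \bigoplus_\lambda \Fcal_\lambda$ with short exact sequences
\[ 0 \longrightarrow \Dcal_\lambda \longrightarrow \Ecal^\lambda \longrightarrow \Fcal_\lambda \longrightarrow 0 \qquad \text{for all } \lambda \in \Q.\]
\end{theorem}

We comment on the relation to earlier work. Theorem \ref{main intro} computes every $c_{\Dcal,\Fcal}^\Ecal$ by reordering a monomial in an enveloping algebra. The bracket is supported at nongeneric Langlands parameters, which lie outside the range of the explicit computations in \cite{Ham}. Its independence of the degrees means that extensions between bundles of arbitrary slopes are governed by the Jacquet modules of the discrete series of $\GL_n(E)$. We do not use the categorical equivalence of \cite{HM} or the hypothesis on which it depends.

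For trivial bundles and in homological degree zero, Theorem \ref{main intro} is dual to the Hopf algebra of Zelevinsky \cite{Zel}, whose interpretation as functions on a unipotent group is explained in \cite{LNT}. The link between cocenters of affine Hecke algebras and the elliptic Hall algebra appears in \cite{CLLSS}. The principle that Euler characteristics turn a Hall algebra into an enveloping algebra goes back to Riedtmann \cite{Rie} and Schofield, and the use of Hecke operators to move along the loop direction comes from \cite{Kap} and \cite{BS}. Our proof transports the relations from trivial bundles to all slopes in this way. It relies on the Lefschetz formula of Hansen-Kaletha-Weinstein \cite{HKW} and on the cohomology of the Lubin-Tate tower \cite{HT}. The main point is that the Weil group lets us change the degrees of the subbundle and of the quotient separately, away from a locus of parameters that is too small to support any class.

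\section{Sheaves on the stacks of vector bundles}

We fix a uniformizer $\varpi$ of $E$, put $\Lambda := \overline{\Q}_\ell$, and fix an isomorphism $\Lambda \simeq \mathbb{C}$. It singles out $\sqrt{q} > 0$. All stacks are over $\overline{\mathbb{F}}_q$. As in \cite{HHS}, we write $\D(-)$ for the six-functor formalism with coefficients in $\Lambda$ obtained from the motivic one of \cite{Sch} by \'etale realization. It satisfies excision, and on $\Bun_n$ it agrees with the category $\D_{\mathrm{lis}}$ of \cite{FS}. For a $p$-adic group $G$, the symbol $\D(G)$ denotes the derived category of smooth representations.

\begin{defn}
By \cite[Th\'eor\`eme 8.2.10]{FF}, a vector bundle $\Vcal$ at a geometric point is a direct sum of semistable bundles $\Vcal^\lambda$ of slope $\lambda$, and there is a unique semistable bundle $\Vcal_{n,d}$ of rank $n \geq 1$ and degree $d$. We set
\[ G_\Vcal := \prod_\lambda \Aut(\Vcal^\lambda) \quad \text{ and } \quad G_{n,d} := \Aut(\Vcal_{n,d}).\]
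The group $G_{n,d}$ is an inner form of $\GL_n(E)$, on which the determinant is the reduced norm. We write $i_\Vcal$ for the inclusion of the stratum of $\Vcal$ in $\Bun_n$.
\end{defn}

\begin{prop}[{\cite[Section VII.7]{FS}}]\label{strata}
The category of sheaves on the stratum of $\Vcal$ is $\D(G_\Vcal)$, and $i_\Vcal^*$ has a fully faithful left adjoint $i_{\Vcal\sharp}$. An object $A \in \D(\Bun_n)$ is compact if and only if all $i_\Vcal^* A$ are compact and almost all are zero. Exterior products of compact objects are compact.
\end{prop}

\begin{defn}
The character $|\cdot|^s$ of $E^\times$ defines a local system on $\Bun_1 = \bigsqcup_\Z [*/\underline{E^\times}]$. We write $|\Lcal|^s$ for its pullback along a family of line bundles $\Lcal$.
\begin{enumerate}[label=(\arabic*)]
\item For families of bundles $\Dcal$ and $\Fcal$ of ranks $n_1$ and $n_2$, we set
\[ K(\Dcal,\Fcal) := |\det \Dcal|^{n_2/2} \otimes |\det \Fcal|^{-n_1/2}\,[\,n_1 \deg \Fcal - n_2 \deg \Dcal\,].\]
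\item Let $\mathfrak{p}$ and $\mathfrak{q}$ be the maps from the stack of short exact sequences to $\Bun_{n_1+n_2}$ and $\Bun_{n_1} \times \Bun_{n_2}$ given by the middle term and the outer terms. The \emph{Eisenstein product} is
\[ A * B := \mathfrak{p}_!\, \mathfrak{q}^*\big((A \boxtimes B) \otimes K\big).\]
\item We put $K_\Vcal := \bigotimes_{\lambda > \mu} K(\Vcal^\lambda, \Vcal^\mu)$, which is a shifted character of $G_\Vcal$, and define
\[ i_{\Vcal!}^\ren A := i_{\Vcal!}(A \otimes K_\Vcal) \quad \text{ and } \quad i_{\Vcal\sharp}^\ren A := i_{\Vcal\sharp}(A \otimes K_\Vcal).\]
\end{enumerate}
\end{defn}

The product $*$ is the normalized Eisenstein functor of \cite{HHS}. It is associative by base change, since $K$ is multiplicative in exact sequences in each variable.

\begin{prop}[{\cite[Theorem 1.2.1 and Section 2]{HHS}, \cite{HI}}]\label{eisenstein}
The Eisenstein product preserves compact objects and has the following properties, functorially in all representations involved.
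\begin{enumerate}[label=(\arabic*)]
\item If $\Dcal$ and $\Fcal$ are semistable of the same slope, then $i_{\Dcal!}A * i_{\Fcal!}B \simeq i_{\Dcal \oplus \Fcal\,!}(A \times B)$, where $\times$ denotes normalized parabolic induction.
\item If $\Vcal_1, \dots, \Vcal_k$ are semistable of strictly decreasing slopes with direct sum $\Vcal$, then
\[ i_{\Vcal_1!}A_1 * \cdots * i_{\Vcal_k!}A_k \simeq i_{\Vcal!}^\ren(A_1 \boxtimes \cdots \boxtimes A_k).\]
\item If $\Dcal$ and $\Fcal$ are semistable with $\mu(\Dcal) < \mu(\Fcal)$, then $i_{\Dcal!}A * i_{\Fcal!}B \simeq i_{\Dcal \oplus \Fcal\,\sharp}^\ren(A \boxtimes B)$.
\end{enumerate}
\end{prop}

\begin{defn}
Let $\Div^1$ be the space of degree one divisors on the curve, and let $\Lambda(1)$ be the local system on it given by the cyclotomic character of $W_E$. We abbreviate $[k](k/2)$ to $\langle k \rangle$. Consider the stack of pairs $(x, \Ecal \subset \Ecal')$ where $\Ecal$ and $\Ecal'$ have rank $n$ and $\Ecal'/\Ecal$ is a line bundle on the divisor $x \in \Div^1$. Let $h$ and $h'$ send such a pair to $\Ecal$ and to $(\Ecal', x)$. The \emph{standard Hecke operator} is
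\[ T(A) := h'_!\, h^* A\, \langle n-1 \rangle .\]
Following \cite[Section IX.2]{FS}, we view $T$ as an endofunctor of $\D(\Bun_n)^\omega$ with an action of $W_E$.
\end{defn}

We write $\Zcal_n$ for the ring of regular functions on the coarse moduli space of $n$-dimensional representations of $W_E$, whose points are the semisimple representations. For an irreducible representation $\pi$ of $G_{n,d}$, we write $\varphi_\pi$ for its usual semisimplified Langlands parameter. It is additive under parabolic induction.

\begin{prop}[{\cite[Sections IX.7 and X.1]{FS}, \cite[Theorem 1.0.3]{HKW}}]\label{spectral}
The ring $\Zcal_n$ acts on the identity functor of $\D(\Bun_n)$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The two induced actions of $\Zcal_n$ on $T$ agree.
\item The functor $T \circ T$ has an automorphism which conjugates the action of $(\gamma, \gamma') \in W_E^2$ to the action of $(\gamma', \gamma)$.
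\item An element $f \in \Zcal_n$ acts on the functors $i_{\Vcal!}^\ren$ and $i_{\Vcal\sharp}^\ren$ through the element of the Bernstein center of $G_\Vcal$ whose value at $\boxtimes_\lambda \pi_\lambda$ is $f(\bigoplus_\lambda \varphi_{\pi_\lambda})$.
\end{enumerate}
\end{prop}

\begin{remark}
The first two properties express that $T$ is the spectral action of a vector bundle on the stack of parameters. In the third one, the factor $K_\Vcal$ absorbs the twist in \cite[Theorem IX.7.2]{FS}, as explained in \cite[Section 1.1]{Han}. The statements for the two functors are equivalent, because both are fully faithful and the natural map $i_{\Vcal\sharp} \to i_{\Vcal!}$ becomes an isomorphism under $i_\Vcal^*$.
\end{remark}

We next recall the formal properties of Hochschild homology that we need; see for instance \cite{HSS} and \cite{Kel}. For a small stable $\Lambda$-linear category $\mathcal{C}$, let $\HH(\mathcal{C})$ be the graded vector space $\bigoplus_i \HH_i(\mathcal{C})$. This construction satisfies the K\"unneth formula, commutes with filtered colimits, and takes semiorthogonal decompositions to direct sums. For perfect complexes on a smooth affine variety $S$, it gives the algebra $\Omega(S)$ of differential forms, on which the Connes operator $\mathsf{B}$ is the de Rham differential.

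An object with an endomorphism has a class in $\HH_0$. This class is invariant under isomorphisms, linear in the endomorphism, and additive in fiber sequences of objects with endomorphisms. In particular, an exact $\Lambda$-linear functor $F: \mathcal{C} \to \mathcal{C}'$ with an endomorphism $\gamma$ has a class in $\HH_0(\mathrm{Fun}(\mathcal{C},\mathcal{C}'))$. Pairing with it under the evaluation functor gives a map
\[ \HH(F,\gamma): \HH(\mathcal{C}) \longrightarrow \HH(\mathcal{C}').\]
These maps inherit the three properties above and are compatible with composition and tensor products. For a $p$-adic group $G$ we put $\HH(G) := \HH(\D(G)^\omega)$, which is the Hochschild homology of its Hecke algebra.

\begin{defn}
The \emph{Hall algebra} is the graded algebra $\Hall := \bigoplus_{n \geq 0} \Hall_n$, where $\Hall_n := \HH(\D(\Bun_n)^\omega)$ and the product is induced by $*$. We let $f \in \Zcal_n$ act on $\Hall_n$ by $\HH(\mathrm{id}, f)$, and set $\partial_\gamma := \HH(T,\gamma)$ for $\gamma \in W_E$. We write $\Hall_\Vcal$ for the image of $\HH(G_\Vcal)$ under $i_{\Vcal!}^\ren$, and $\Hall^\lambda$ for the sum of the spaces $\Hall_\Vcal$ with $\Vcal$ zero or semistable of slope $\lambda$.
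\end{defn}

\begin{lemma}\label{triangular}
We have $\Hall = \bigoplus_\Vcal \Hall_\Vcal$ with $\Hall_\Vcal \simeq \HH(G_\Vcal)$. Each $\Hall^\lambda$ is a subalgebra whose product is given by parabolic induction. If $\Vcal$ has slopes $\lambda_1 > \cdots > \lambda_k$, multiplication yields an isomorphism
\[ \Hall_{\Vcal^{\lambda_1}} \otimes \cdots \otimes \Hall_{\Vcal^{\lambda_k}} \xrightarrow{\ \sim\ } \Hall_\Vcal .\]
\end{lemma}

\begin{proof}
By Proposition \ref{strata}, the category $\D(\Bun_n)^\omega$ is the filtered union of the subcategories of objects extended by zero from open substacks with finitely many strata. Excision gives each of them a semiorthogonal decomposition into the categories $i_{\Vcal!}\D(G_\Vcal)^\omega$. This proves the first assertion. The others follow from Proposition \ref{eisenstein} and the K\"unneth formula.
\end{proof}

\begin{remark}
Up to the twists $K_\Vcal$, the component $c_{\Dcal,\Fcal}^\Ecal$ of the product is induced by the functor $i_\Ecal^*(i_{\Dcal!}A * i_{\Fcal!}B)$. By base change, this is the compactly supported cohomology of the space of subbundles of $\Ecal$ isomorphic to $\Dcal$ with quotient isomorphic to $\Fcal$, taken with coefficients in $(A \boxtimes B) \otimes K$. In particular, $c_{\Dcal,\Fcal}^\Ecal$ vanishes unless $\Ecal$ is an extension of $\Fcal$ by $\Dcal$.
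\end{remark}

\section{Segments and primitive classes}

This section constructs the classes $P_d(\alpha)$, shows that their ordered monomials form a basis of $\Hall$, and recognizes them by their supports. We write $\unr \simeq \mathbb{G}_m$ for the group of unramified characters of $E^\times$, which twists representations of $G_{n,d}$ through the determinant. We put $\nu := |\cdot| \in \unr$.

\begin{defn}\label{segments}
A \emph{segment} of rank $n$ is a set $\Delta = \{\rho, \nu\rho, \dots, \nu^{k-1}\rho\}$, where $\rho$ is an irreducible supercuspidal representation of $\GL_{n/k}(E)$. Its \emph{parameter} is $\varphi_\Delta := \bigoplus_{\sigma \in \Delta} \varphi_\sigma$.
\begin{enumerate}[label=(\arabic*)]
\item Each $\unr$-orbit $\orb$ in the set $\Seg_n$ of segments of rank $n$ is a quotient of $\unr$ by a finite group, and hence a variety isomorphic to $\mathbb{G}_m$. We set
\[ \Omega(\Seg_n) := \bigoplus_{\orb \subset \Seg_n} \Omega(\orb) \quad \text{ and } \quad \nil := \bigoplus_{n \geq 1} \Omega(\Seg_n).\]
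\item For $0 < j < k$, we cut $\Delta$ into $l_j(\Delta) := \{\rho, \dots, \nu^{j-1}\rho\}$ and $r_j(\Delta) := \{\nu^j\rho, \dots, \nu^{k-1}\rho\}$. For $\alpha, \beta \in \nil$ we define, on each orbit,
\[ \alpha \circ \beta := \sum_{0<j<k} l_j^*\alpha \wedge r_j^*\beta .\]
This product is associative. We regard $\nil$ as a Lie superalgebra, in which $1$-forms are odd, with the bracket $[\alpha,\beta] := \alpha \circ \beta - (-1)^{|\alpha||\beta|}\beta \circ \alpha$.
\end{enumerate}
\end{defn}

Note that $\varphi_\Delta$ is multiplicity free and determines $\Delta$. By \emph{discrete series} we mean essentially square integrable irreducible representations.

\begin{prop}[{\cite{Zel}, \cite{DKV}, \cite{Tad}}]\label{discrete series}
The Jacquet-Langlands correspondence gives a bijection $\Delta \mapsto \delta_d(\Delta)$ from $\Seg_n$ to the discrete series of $G_{n,d}$, compatible with twists and parameters.
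\begin{enumerate}[label=(\arabic*)]
\item The characters of the discrete series are linearly independent on the elliptic regular set.
\item For each slope $\lambda$, the Grothendieck groups of finite length representations of the groups $G_{n,d}$ with $d/n = \lambda$ form, after adjoining a unit, a polynomial ring on the discrete series under $\times$.
\item The nonzero normalized Jacquet modules of $\delta_0(\Delta)$ along lower triangular maximal parabolic subgroups are the representations $\delta_0(l_j\Delta) \boxtimes \delta_0(r_j\Delta)$.
\end{enumerate}
\end{prop}

We also use Bernstein's second adjointness, the geometric lemma, the Bernstein center and the rationality of intertwining operators, for which we refer to \cite{Ren}.

\begin{defn}
Let $G = G_{n,d}$ and let $S = \mathrm{Spec}(R)$ be a smooth affine variety. A \emph{family} over $S$ is a smooth $R[G]$-module $\pi$ whose invariants under each compact open subgroup are finite projective over $R$. The functor sending $A \in \D(G)^\omega$ to the $R$-dual of the perfect complex $\RHom_G(A,\pi)$ induces a map
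\[ \tr_\pi : \HH(G) \longrightarrow \Omega(S).\]
For a finite length representation $\sigma_1 \boxtimes \cdots \boxtimes \sigma_k$ of a standard Levi subgroup, we write $\tr_{(\sigma_1,\dots,\sigma_k)}$ for the map attached to the family $\sigma_1\chi_1 \times \cdots \times \sigma_k\chi_k$ over $\unr^k$.
\end{defn}

In degree zero, $\tr_\pi$ is the usual trace of a test function. In all degrees it is additive in $\pi$, commutes with pullback in $S$, and carries $\mathsf{B}$ to the de Rham differential. If an element of the Bernstein center acts on $\pi$ by $r \in R$, then $\tr_\pi$ carries its action to multiplication by $r$.

\begin{prop}\label{trace theorems}
Let $G = G_{n,d}$.
\begin{enumerate}[label=(\arabic*)]
\item \textup{(Bernstein-Deligne-Kazhdan \cite{BDK})} A linear form on the Grothendieck group of $G$ is the trace of a class in $\HH_0(G)$ if it is supported on finitely many Bernstein blocks and is regular on every family $\sigma_1\chi_1 \times \cdots \times \sigma_k\chi_k$.
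\item \textup{(Kazhdan \cite{Kaz} in degree zero, Solleveld \cite{Sol} in all degrees)} A class in $\HH(G)$ is zero if it is killed by every map $\tr_{(\sigma_1,\dots,\sigma_k)}$.
\end{enumerate}
\end{prop}

Fix a slope $\lambda$, and let $\nil^\lambda$ be the sum of the spaces $\Omega(\Seg_n)$ with $n\lambda \in \Z$. Take $h \in \Hall^\lambda$ of positive rank. For discrete series $\delta_1, \dots, \delta_k$, the form $\tr_{(\delta_1,\dots,\delta_k)}(h)$ is invariant under the stabilizers of the $\delta_i$ in $\unr$, and so descends to a product of orbits of segments. Only finitely many such products contribute, since $h$ is supported on finitely many blocks. The forms are symmetric in the $\delta_i$, since intertwining operators identify the permuted families over a dense open subset of $\unr^k$. We thus obtain graded symmetric tensors
\[ h^{(k)} \in \big((\nil^\lambda)^{\otimes k}\big)^{S_k} \qquad \text{for } k \geq 1,\]
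which vanish when $k$ exceeds the rank of $h$. By Proposition \ref{discrete series}, every $\tr_{(\sigma_1,\dots,\sigma_k)}(h)$ is a linear combination of pullbacks of the $h^{(l)}$ with $l \geq k$. Hence the tensors $h^{(k)}$ determine $h$.

\begin{lemma}\label{primitive classes}
For $\alpha \in \Omega(\Seg_n)$ and $d \in \Z$, there is a unique class $P_d(\alpha) \in \Hall_{\Vcal_{n,d}}$ with $P_d(\alpha)^{(1)} = \alpha$ and $P_d(\alpha)^{(k)} = 0$ for all $k \geq 2$.
\end{lemma}

\begin{proof}
Only existence remains, and we may take $\alpha \in \Omega(\orb)$ for a single orbit $\orb$. For a function $f$ on $\orb$, consider the linear form with value $f(\Delta)$ on $\delta_d(\Delta)$ for $\Delta \in \orb$ and value zero on all other monomials in the discrete series. It vanishes on properly induced representations, is regular in unramified twists, and is supported on one block. Proposition \ref{trace theorems} therefore provides $P_d(f)$. We then put $P_d(\mathrm{d}f) := \mathsf{B}P_d(f)$.

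The central element $\varpi \in G_{n,d}$ acts on the discrete series in $\orb$ by a nonconstant invertible function $u$. We may thus take $P_d(\mathrm{d}u/u) := \varpi^{-1} \cdot P_d(\mathrm{d}u)$. As $\orb \simeq \mathbb{G}_m$, the exact forms and $\mathrm{d}u/u$ span all $1$-forms.
\end{proof}

We call the classes $P_d(\alpha)$ \emph{primitive}. By uniqueness, the Bernstein center acts on them by multiplying $\alpha$ with its values on the discrete series.

\begin{lemma}\label{products in one slope}
Let $h$ be a product $P_{d_1}(\alpha_1) \cdots P_{d_k}(\alpha_k)$ of primitive classes of the same slope $\lambda$.
\begin{enumerate}[label=(\arabic*)]
\item We have $h^{(l)} = 0$ for $l > k$, and $h^{(k)} = \sum_{w \in S_k} w(\alpha_1 \otimes \cdots \otimes \alpha_k)$.
\item If $\lambda = 0$ and $k = 2$, we have $h^{(1)} = \alpha_1 \circ \alpha_2$.
\end{enumerate}
In particular, all $\alpha, \beta \in \nil$ satisfy
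\begin{equation}\label{relation in degree zero}
[P_0(\alpha), P_0(\beta)] = P_0([\alpha,\beta]).
\end{equation}
\end{lemma}

\begin{proof}
By second adjointness, the trace of $h$ on a family is the trace of $P_{d_1}(\alpha_1) \otimes \cdots \otimes P_{d_k}(\alpha_k)$ on its Jacquet module along the lower triangular parabolic subgroup. The second statement then follows from Proposition \ref{discrete series}.

For the first statement, consider a family $\delta_1\chi_1 \times \cdots \times \delta_l\chi_l$. The geometric lemma filters its Jacquet module by families of the form
\[ \boxtimes_{i=1}^k \big(\sigma_{i1}\chi_1 \times \cdots \times \sigma_{il}\chi_l\big),\]
where $\sigma_{1j} \boxtimes \cdots \boxtimes \sigma_{kj}$ is a constituent of a Jacquet module of $\delta_j$ and factors of rank zero are allowed. A primitive class has trace zero on properly induced families. Hence a term contributes only if for each $i$ exactly one $\sigma_{ij}$ has positive rank. Every $j$ must occur, which forces $l \leq k$. For $l = k$, the contributing terms are the permutations of $\delta_1\chi_1 \boxtimes \cdots \boxtimes \delta_k\chi_k$, each appearing once.

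Finally, the tensors $h^{(2)}$ cancel in a supercommutator, so \eqref{relation in degree zero} follows from the uniqueness in Lemma \ref{primitive classes}.
\end{proof}

\begin{prop}\label{PBW}
Choose a homogeneous basis of each $\Omega(\Seg_n)$, and totally order the resulting classes $P_d(\alpha)$ so that larger slopes $d/n$ come first. The ordered monomials in these classes, with no odd class repeated, form a basis of $\Hall$.
\end{prop}

\begin{proof}
By Lemma \ref{triangular} it is enough to treat each $\Hall^\lambda$. Filter it by the subspaces of classes $h$ with $h^{(l)} = 0$ for all $l > k$. The filtration is finite in each rank, and $h \mapsto h^{(k)}$ embeds the $k$-th graded piece in the graded symmetric tensors. By Lemma \ref{products in one slope}, the ordered monomials of length $k$ lie in the $k$-th step and map to a basis of these tensors.
\end{proof}

\begin{lemma}\label{small support}
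Let $\Sigma$ be the $\unr$-orbit of an $n$-dimensional semisimple representation of $W_E$, and let $I_\Sigma \subset \Zcal_n$ be its ideal. If $h \in \Hall_n$ is killed by a power of $I_\Sigma$, then $h$ is a sum of classes $P_d(\alpha)$ with $\alpha$ supported on the segments whose parameters lie in $\Sigma$.
\end{lemma}

\begin{proof}
The orbit $\Sigma$ is a closed curve, as one sees from the determinant of a Frobenius element. By Proposition \ref{spectral}, we may assume $h \in \Hall_\Vcal$ for a single $\Vcal$. By the K\"unneth formula, $h$ is determined by its traces on the families for $G_\Vcal$ induced from discrete series. Such a family has a base $\unr^k$, where $k$ is at least the number of slopes of $\Vcal$. The ring $\Zcal_n$ acts on the trace through the map
\[ (\chi_1, \dots, \chi_k) \longmapsto \varphi_{\Delta_1\chi_1} \oplus \cdots \oplus \varphi_{\Delta_k\chi_k}.\]
If this map does not land in $\Sigma$, the trace of $h$ is a torsion element of $\Omega(\unr^k)$ and hence zero. The map has finite fibers, so it lands in $\Sigma$ only if $k = 1$ and $\varphi_{\Delta_1} \in \Sigma$.
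\end{proof}

\begin{lemma}\label{linearity}
Let $\orb_1 \subset \Seg_{n_1}$ and $\orb_2 \subset \Seg_{n_2}$ be orbits, and put $n = n_1 + n_2$. Let $\Zcal_n$ act on $\Omega(\orb_1 \times \orb_2) = \Omega(\orb_1) \otimes \Omega(\orb_2)$ through the map $(\Delta_1,\Delta_2) \mapsto \varphi_{\Delta_1} \oplus \varphi_{\Delta_2}$. For all integers $i$ and $j$, the map $\alpha \otimes \beta \mapsto P_i(\alpha)P_j(\beta)$ is $\Zcal_n$-linear.
\end{lemma}

\begin{proof}
The product is induced by one of the three functors in Proposition \ref{eisenstein}. On each of them, $f \in \Zcal_n$ acts through the element of the Bernstein center of $G_{n_1,i} \times G_{n_2,j}$ with value $f(\varphi_{\pi_1} \oplus \varphi_{\pi_2})$ at $\pi_1 \boxtimes \pi_2$. For unequal slopes this is Proposition \ref{spectral}. For equal slopes we also use the compatibility of the Bernstein center with parabolic induction. On any block this element is a finite sum of tensors of central elements, and so it acts on $P_i(\alpha) \otimes P_j(\beta)$ through its restriction to $\orb_1 \times \orb_2$.
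\end{proof}

\section{Extensions and Hecke operators}

We now determine the operators $\partial_\gamma$. The first step is the usual compatibility between Hecke operators and Eisenstein series, due to Braverman-Gaitsgory \cite{BG} for algebraic curves and to Hamann \cite[Theorem 6.1]{Ham} for Borel subgroups on the Fargues-Fontaine curve. A general version is announced in \cite{HHS}; see also \cite{HI}. We include the short argument for the case at hand, since the exact twists matter to us.

\begin{prop}\label{leibniz}
For every $\gamma \in W_E$, the operator $\partial_\gamma$ is a derivation of $\Hall$.
\end{prop}

\begin{proof}
We begin by checking that the local systems on $\Div^1$ satisfy
\begin{equation}\label{class field theory}
|\Ocal(x)|^s \simeq \Lambda(-s) \qquad \text{for } s \in \tfrac12\Z .
\end{equation}
By Lubin-Tate theory the left side is $\Lambda(\pm s)$ with a sign independent of $s$, so we may take $s = 1$. The Banach-Colmez space of sections of $\Ocal(1)$ is a perfectoid open disc on which $\varpi$ acts as the $q$-power map \cite[Section II.2.1]{FS}. Hence $E^\times$ acts on its top compactly supported cohomology, by transport of structure, through $|\cdot|$. It follows that $|\Ocal(x)|$ is the top cohomology of the space of sections of $\Ocal(x)$. That space is an $\underline{E}$-torsor over the line $\Ocal(x)|_x$ on the untilt, so its top cohomology is $\Lambda(-1)$. This proves \eqref{class field theory}.

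Let $A$ and $B$ be compact sheaves in ranks $n_1$ and $n_2$, and put $n = n_1 + n_2$. Let $Y$ be the stack classifying an exact sequence $0 \to \Dcal \to \Ecal \to \Fcal \to 0$ together with a modification $(x, \Ecal \subset \Ecal')$ as in the definition of $T$. By base change, $T(A * B)$ is the $!$-pushforward to $\Bun_n \times \Div^1$ of the sheaf
\[ A(\Dcal) \otimes B(\Fcal) \otimes K(\Dcal,\Fcal)\,\langle n-1 \rangle \]
on $Y$. The modification amounts to a line in $\Ecal(x)/\Ecal$. Let $Y_1$ be the closed substack where this line lies in $\Dcal(x)/\Dcal$, and let $Y_2$ be its open complement.

On $Y_1$ the line defines a modification $\Dcal \subset \Dcal'$, and $\Dcal'$ is a subbundle of $\Ecal'$ with quotient $\Fcal$. Given $\Dcal \subset \Dcal' \subset \Ecal'$, the choices of $\Ecal$ are the kernels of the maps $\Ecal' \to \Dcal'/\Dcal$ which extend the projection from $\Dcal'$. They form a torsor under the vector bundle $\Hom(\Fcal|_x, \Dcal'/\Dcal)$ of rank $n_2$ on the untilt, whose compactly supported cohomology is $\Lambda\langle -2n_2 \rangle$. Moreover, \eqref{class field theory} gives $K(\Dcal,\Fcal) \simeq K(\Dcal',\Fcal)\langle n_2 \rangle$. Since $(n-1) - 2n_2 + n_2 = n_1 - 1$, the contribution of $Y_1$ is $T(A) * B$.

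On $Y_2$ the bundle $\Dcal$ is a subbundle of $\Ecal'$, and $\Fcal \subset \Fcal' := \Ecal'/\Dcal$ is a modification. These data determine $\Ecal$ as the preimage of $\Fcal$. By \eqref{class field theory} we have $K(\Dcal,\Fcal) \simeq K(\Dcal,\Fcal')\langle -n_1 \rangle$. Since $(n-1) - n_1 = n_2 - 1$, the contribution of $Y_2$ is $A * T(B)$.

Excision now yields a $W_E$-equivariant fiber sequence of functors
\[ A * T(B) \longrightarrow T(A * B) \longrightarrow T(A) * B, \]
and the assertion follows from the additivity of $\HH(-,\gamma)$.
\end{proof}

To evaluate $\partial_\gamma$ on primitive classes, we consider the functor
\[ F_d := i_{\Vcal_{n,d+1}}^* \circ T \circ i_{\Vcal_{n,d}!} : \D(G_{n,d}) \longrightarrow \D(G_{n,d+1})\]
and its right adjoint $M_d$, on which each $\gamma \in W_E$ acts by adjunction. For a compact open subgroup $U$ of $G_{n,d}$, the functor $F_d$ sends the compact induction of the trivial representation of $U$ to $R\Gamma_c(\mathcal{M}_U, \Lambda)\langle n-1\rangle$. Here $\mathcal{M}_U$ is the local Shimura variety of modifications $\Vcal_{n,d} \subset \Vcal_{n,d+1}$ at level $U$ \cite[Section IX.3]{FS}. For $d = 0$ these spaces form the Lubin-Tate tower.

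\begin{defn}\label{multiplicity}
Let $\Delta \in \Seg_n$. The complex $M_d(\delta_{d+1}(\Delta))$ is admissible, as $F_d$ preserves compact objects. Its constituents have parameter $\varphi_\Delta$ by Proposition \ref{spectral}, so its total cohomology has finite length. Hence it has a finite $\gamma$-stable filtration with graded pieces $\sigma_a[k_a]$, where $\sigma_a$ is irreducible and $\gamma$ acts by a scalar $c_a$. We set
\[ m_{\gamma,d}(\Delta) := \sum_a (-1)^{k_a} c_a\, [\sigma_a : \Delta],\]
where $[\sigma : \Delta]$ is the coefficient of $\delta_d(\Delta)$ when $\sigma$ is written as a polynomial in the discrete series.
\end{defn}

\begin{prop}\label{cited cohomology}
Let $\Delta \in \Seg_n$.
\begin{enumerate}[label=(\arabic*)]
\item \textup{(\cite[Theorem 1.0.2]{HKW})} We have $m_{1,d}(\Delta) = n$ for every $d \in \Z$.
\item \textup{(\cite[Theorem VII.1.5]{HT}; see also \cite[Th\'eor\`eme 4.1.2]{Dat})} For every $\gamma \in W_E$ we have
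\[ m_{\gamma,0}(\Delta) = t_\gamma(\Delta) := \tr \varphi_\Delta(\gamma^{\epsilon}),\]
where $\epsilon = \pm 1$ depends only on the conventions for the Artin map and the group actions.
\end{enumerate}
\end{prop}

\begin{remark}
Let us spell out the translation. For inner forms of $\GL_n$, the first cited theorem says that the class of $M_d(\delta_{d+1}(\Delta))$ is $n\,\delta_d(\Delta)$ plus a virtual representation whose character vanishes on the elliptic regular set. The latter has no linear terms in the discrete series, by Proposition \ref{discrete series}. The second cited theorem writes the class for $d = 0$ as an alternating sum with one term for each irreducible constituent of $\varphi_\Delta$. Each constituent is paired with an elliptic representation, which is congruent to $\pm\delta_0(\Delta)$ modulo induced representations with the same alternating sign. The twist by $(n-1)/2$ in that theorem is absorbed by the definition of $T$.

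The value of $\epsilon$ will play no role. We use that $t_\gamma(\Delta) = t_\gamma(l_j\Delta) + t_\gamma(r_j\Delta)$, which implies
\begin{equation}\label{derivation of n}
t_\gamma[\alpha,\beta] = [t_\gamma\alpha,\beta] + [\alpha,t_\gamma\beta] \qquad \text{for all } \alpha,\beta \in \nil .
\end{equation}
\end{remark}

\begin{prop}\label{hecke on primitives}
We have $\partial_\gamma P_d(\alpha) = P_{d+1}(t_\gamma\alpha)$ for all $\alpha \in \nil$, $d \in \Z$ and $\gamma \in W_E$.
\end{prop}

\begin{proof}
Take $\alpha \in \Omega(\orb)$ for an orbit $\orb \subset \Seg_n$, and let $\Sigma$ be the orbit of the corresponding parameters. The ideal $I_\Sigma$ kills $P_d(\alpha)$, and hence kills $\partial_\gamma P_d(\alpha)$ by Proposition \ref{spectral}. As $T$ raises degrees by one, Lemma \ref{small support} gives $\partial_\gamma P_d(\alpha) = P_{d+1}(\alpha')$ for some $\alpha' \in \Omega(\orb)$.

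Fix $\Delta \in \orb$, put $\delta' := \delta_{d+1}(\Delta)$, and let $e: \unr \to \orb$ be the \'etale map $\chi \mapsto \Delta\chi$. Let $\chi^{\mathrm{u}}$ be the universal unramified character, with values in $R := \Ocal(\unr)$. By adjunction, $e^*\alpha'$ is the image of $P_d(\alpha)$ under the map induced by the functor
\[ A \longmapsto \RHom\big(A, M_d(\delta' \otimes \chi^{\mathrm{u}})\big)^\vee \]
together with its endomorphism $\gamma$, where the dual is taken over $R$. The valuation of the determinant cuts the tower $(\mathcal{M}_U)$ into open and closed pieces indexed by $\Z$, which the groups $G_{n,d}$, $G_{n,d+1}$ and $W_E$ permute by translations through their valuations. It follows that
\[ M_d(\delta' \otimes \chi^{\mathrm{u}}) \simeq M_d(\delta') \otimes \chi^{\mathrm{u}},\]
where the action of $\gamma$ is multiplied by a power $u_\gamma$ of $\chi^{\mathrm{u}}(\varpi)$. The filtration in Definition \ref{multiplicity} therefore gives
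\[ e^*\alpha' = u_\gamma \sum_a (-1)^{k_a} c_a \tr_{(\sigma_a)}\big(P_d(\alpha)\big) = u_\gamma\, m_{\gamma,d}(\Delta)\, e^*\alpha .\]
For the second equality we used that $\delta_d(\Delta)$ is the only discrete series with parameter $\varphi_\Delta$. The function $u_\gamma$ has value $1$ at the trivial character, and $\Delta$ was arbitrary. We conclude that $m_{\gamma,d}$ is a regular function on $\orb$ and that $\alpha' = m_{\gamma,d}\,\alpha$.

The operators $\partial_\gamma$ and $\partial_1$ commute by Proposition \ref{spectral}. Applying both composites to $P_d(1)$, we find $m_{\gamma,d+1}\, m_{1,d} = m_{1,d+1}\, m_{\gamma,d}$. Proposition \ref{cited cohomology} now shows first that $m_{\gamma,d}$ is independent of $d$, and then that it equals $t_\gamma$.
\end{proof}

\section{Structure theorems for the Hall algebra}

We are ready to prove the three theorems of the introduction. Together with Propositions \ref{leibniz} and \ref{hecke on primitives}, the following result establishes Theorem \ref{main intro}.

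\begin{theorem}\label{main}
For all $\alpha, \beta \in \nil$ and $i, j \in \Z$, we have
\begin{equation}\label{loop relation}
[P_i(\alpha), P_j(\beta)] = P_{i+j}([\alpha,\beta]).
\end{equation}
The resulting homomorphism $U(\nil[z,z^{-1}]) \to \Hall$ is an isomorphism.
\end{theorem}

\begin{proof}
Once \eqref{loop relation} is known, the homomorphism takes a Poincar\'e-Birkhoff-Witt basis to the basis of Proposition \ref{PBW}. It thus suffices to prove \eqref{loop relation}.

Fix orbits $\orb_1 \subset \Seg_{n_1}$ and $\orb_2 \subset \Seg_{n_2}$, and put $S := \orb_1 \times \orb_2$ and $n := n_1 + n_2$. We must show the vanishing of the linear map
\[ \Phi: \Omega(S)[z_1^{\pm1}, z_2^{\pm1}] \longrightarrow \Hall_n, \qquad (\alpha \otimes \beta)z_1^iz_2^j \longmapsto [P_i(\alpha), P_j(\beta)] - P_{i+j}([\alpha,\beta]).\]
Let $t'_\gamma$ and $t''_\gamma$ be the pullbacks of $t_\gamma$ from the two factors of $S$, and set
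\[ v_\gamma := t'_\gamma z_1 + t''_\gamma z_2 .\]
The map $\Phi$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It vanishes on $\Omega(S)$. This is the relation \eqref{relation in degree zero}.
\item We have $\Phi(v_\gamma m) = \partial_\gamma\Phi(m)$. This follows from Propositions \ref{leibniz} and \ref{hecke on primitives} together with \eqref{derivation of n}.
\item We have $\Phi(z_1^{n_1}z_2^{n_2}m) = \tau\Phi(m)$, where $\tau$ is the automorphism of $\Hall$ induced by $\Ecal \mapsto \Ecal(1)$. Indeed, this twist preserves exact sequences and $K$, so $\tau$ is multiplicative. It identifies $G_{r,d}$ with $G_{r,d+r}$, so $\tau P_d(\alpha) = P_{d+r}(\alpha)$ for $\alpha \in \Omega(\Seg_r)$.
\item It is $\Zcal_n$-linear. For the first term this is Lemma \ref{linearity}. For the second term it holds because $\varphi_\Delta = \varphi_{l_j\Delta} \oplus \varphi_{r_j\Delta}$.
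\end{enumerate}
Let $C$ be the $\Ocal(S)$-subalgebra of $\Ocal(S)[z_1,z_2]$ generated by the elements $v_\gamma$. The space $C \cdot \Omega(S)$ is spanned by products of a monomial in the $v_\gamma$ with a form on $S$. Hence $\Phi$ vanishes on it by (a) and (b).

Let $J \subset \Ocal(S)$ be the ideal generated by the functions $g_\gamma := n_2t'_\gamma - n_1t''_\gamma$. Since $v_1 = n_1z_1 + n_2z_2$, we have
\[ g_\gamma z_1 = n_2v_\gamma - t''_\gamma v_1 \quad \text{ and } \quad g_\gamma z_2 = t'_\gamma v_1 - n_1v_\gamma .\]
Thus $C$ contains $Jz_1$ and $Jz_2$, and we obtain
\begin{equation}\label{vanishing off the diagonal}
\Phi\big(J^{i+j}\,\Omega(S)\,z_1^iz_2^j\big) = 0 \qquad \text{for all } i,j \geq 0 .
\end{equation}
At a zero $(\Delta_1,\Delta_2)$ of $J$, the representations $\varphi_{\Delta_1}^{\oplus n_2}$ and $\varphi_{\Delta_2}^{\oplus n_1}$ are isomorphic. Parameters of segments are multiplicity free, so this forces $\Delta_1 = \Delta_2$. The zero locus of $J$ therefore maps into the orbit
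\[ \Sigma := \{\varphi_\Delta \oplus \varphi_\Delta : \Delta \in \orb_1\}.\]
By the Nullstellensatz, some power of $I_\Sigma$ maps into $J^{i+j}$. In view of (d) and \eqref{vanishing off the diagonal}, this power kills $\Phi(\omega z_1^iz_2^j)$ for every $\omega \in \Omega(S)$. No segment has its parameter in $\Sigma$, again by multiplicity freeness. Lemma \ref{small support} then yields $\Phi(\omega z_1^iz_2^j) = 0$ for $i,j \geq 0$, and (c) extends this to all $i$ and $j$.
\end{proof}

\begin{remark}
The theorem reveals symmetries that are not apparent on $\Bun_n$. For every integer $k$, the rule $P_d(\alpha) \mapsto P_{kd}(\alpha)$ defines an algebra endomorphism of $\Hall$. For $k = 0$ it is a retraction onto $\bigoplus_n \HH(\GL_n(E))$, which extends the Jacquet-Langlands correspondence multiplicatively to all vector bundles.
\end{remark}

\begin{defn}
Consider the orbit of segments $\{\nu^{(1-n)/2}\chi, \dots, \nu^{(n-1)/2}\chi\}$ with $\chi \in \unr$. Let $e_{n,m} \in \nil$ be the function which equals $\chi(\varpi)^{-m}$ on this orbit and zero on all others. For $x = (n,d) \in \Z_{>0} \times \Z$, we set $w_x := P_d(e_{n,d})$.
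\end{defn}

\begin{theorem}\label{elliptic}
The subalgebra $\mathbf{U} \subset \Hall$ generated by the elements $w_x$ has the defining relations
\begin{equation}\label{skein relation}
[w_x,w_y] = \big(q^{\det(x,y)/2} - q^{-\det(x,y)/2}\big)\,w_{x+y},
\end{equation}
and is generated by the elements $w_{(1,d)}$ with $d \in \Z$.
\end{theorem}

\begin{proof}
Cut the segment of length $n+n'$ centered at $\chi$ after its first $n$ terms. The two pieces are centered at $\nu^{-n'/2}\chi$ and $\nu^{n/2}\chi$. As $\nu(\varpi) = q^{-1}$, we find
\[ e_{n,m} \circ e_{n',m'} = q^{(nm'-n'm)/2}\,e_{n+n',m+m'}.\]
Hence the linearly independent elements $e_{n,d}z^d$ span a Lie subalgebra of $\nil[z,z^{-1}]$ with the bracket \eqref{skein relation}. Theorem \ref{main} identifies $\mathbf{U}$ with its enveloping algebra. For the last assertion, observe that each $(n+1,d)$ with $n \geq 1$ is a sum of two nonproportional vectors of the form $(n,a)$ and $(1,b)$.
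\end{proof}

Morton-Samuelson \cite{MS} show that the relations \eqref{skein relation}, with $x$ and $y$ ranging over $\Z^2$ and with a parameter $s$ in place of $\sqrt{q}$, present the HOMFLYPT skein algebra of the torus. They identify that algebra with a specialization of the elliptic Hall algebra in \cite[Theorem 5.6]{MS}. We thus obtain Theorem \ref{elliptic intro}.

For the remaining theorem we use the language of polygons. A \emph{letter} is a homogeneous primitive class, and its \emph{vector} is the pair of its rank and degree. A \emph{word} is a product of letters, and its \emph{polygon} is the concatenation of their vectors. If the polygon is concave, it is the Harder-Narasimhan polygon of a bundle $\Vcal$, and the word lies in $\Hall_\Vcal$. Such words span $\Hall_\Vcal$ by Proposition \ref{PBW}.

Whenever two adjacent letters $a$ and $b$ have strictly increasing slopes, we may write $ab = \pm ba + [a,b]$, where $[a,b]$ is again a letter by Theorem \ref{main}. We call the two terms the \emph{swap} and the \emph{merge}. A merge shortens the word and a swap reduces the number of pairs of letters with increasing slopes. After finitely many steps, every word thus becomes a sum of words with concave polygons. Both moves raise the polygon, as Figure \ref{moves} shows.

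\begin{figure}[H]
\begin{tikzpicture}[scale=0.65]
\draw[thick,blue] (0,0) -- (2.5,0) node[midway,below] {$a$};
\draw[thick,red] (2.5,0) -- (4,2.5) node[midway,right] {$b$};
\draw[->] (4.8,1.2) -- (5.8,1.2);
\begin{scope}[xshift=6.5cm]
\draw[dotted] (0,0) -- (2.5,0) -- (4,2.5);
\draw[thick,red] (0,0) -- (1.5,2.5) node[midway,left] {$b$};
\draw[thick,blue] (1.5,2.5) -- (4,2.5) node[midway,above] {$a$};
\end{scope}
\node at (11.4,1.2) {$+$};
\begin{scope}[xshift=12.2cm]
\draw[dotted] (0,0) -- (2.5,0) -- (4,2.5);
\draw[thick,violet] (0,0) -- (4,2.5) node[midway,above left] {$[a,b]$};
\end{scope}
\end{tikzpicture}
\caption{The swap and the merge}\label{moves}
\end{figure}

\begin{lemma}\label{positivity}
The words in the letters $w_x$ with concave polygons, taken up to reordering letters of equal slope, form a basis of $\mathbf{U}$. Let $W$ be any word in these letters.
\begin{enumerate}[label=(\arabic*)]
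\item All coefficients of $W$ in this basis are nonnegative.
\item Suppose that the letters of $W$ can be partitioned into subwords $W_1, \dots, W_c$ such that a sequence of merges turns each $W_i$ into a multiple of a single letter $w_{y_i}$. Then the basis element with letters $w_{y_1}, \dots, w_{y_c}$ has a positive coefficient in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Letters of equal slope commute by \eqref{skein relation}, so the asserted basis is a Poincar\'e-Birkhoff-Witt basis. If the slope of $x$ is less than that of $y$, then $w_xw_y$ is the sum of $w_yw_x$ and a positive multiple of $w_{x+y}$. This proves the first statement. It also shows that $\xi_{y_i}(W_i) > 0$, where $\xi_y$ denotes the coefficient of $w_y$.

Now give the enveloping algebra $\mathbf{U}$ its usual coproduct, and let $\xi$ be the composite of the iterated coproduct with $\xi_{y_1} \otimes \cdots \otimes \xi_{y_c}$. On any word, $\xi$ is the sum of $\prod_i \xi_{y_i}(W_i')$ over all ordered partitions into subwords $W_1', \dots, W_c'$. Subwords of basis elements are basis elements. Hence $\xi$ is positive on the basis element in the statement and zero on all others. In $\xi(W)$ every term is nonnegative and the given partition contributes a positive term.
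\end{proof}

\begin{theorem}\label{support}
For vector bundles $\Dcal$, $\Ecal$ and $\Fcal$, the following conditions are equivalent.
\begin{enumerate}[label=(\roman*)]
\item The map $c_{\Dcal,\Fcal}^\Ecal$ is nonzero.
\item There are decompositions $\Dcal \simeq \bigoplus_\lambda \Dcal_\lambda$ and $\Fcal \simeq \bigoplus_\lambda \Fcal_\lambda$ such that $\Dcal_\lambda \oplus \Fcal_\lambda$ has the rank and degree of $\Ecal^\lambda$, all slopes of $\Dcal_\lambda$ are at most $\lambda$, and all slopes of $\Fcal_\lambda$ are at least $\lambda$.
\item There are decompositions $\Dcal \simeq \bigoplus_\lambda \Dcal_\lambda$ and $\Fcal \simeq \bigoplus_\lambda \Fcal_\lambda$ such that each $\Ecal^\lambda$ is an extension of $\Fcal_\lambda$ by $\Dcal_\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). There are then concave words for $\Dcal$ and for $\Fcal$ whose concatenation is carried by swaps and merges to a concave word for $\Ecal$. Take a letter of the final word, say of slope $\lambda$, and follow the subword of those letters that eventually merge into it. Each move either leaves the polygon of this subword unchanged or raises it, and at the end the polygon is a line segment of slope $\lambda$. Its initial polygon therefore lies on or below this segment. In particular, its first letter has slope at most $\lambda$ and its last letter has slope at least $\lambda$.

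The letters from $\Dcal$ come first and the letters from $\Fcal$ come last, each group with nonincreasing slopes. Hence all letters of the subword from $\Dcal$ have slope at most $\lambda$, and all those from $\Fcal$ have slope at least $\lambda$. Collecting the semistable bundles attached to these letters, over all final letters of slope $\lambda$, we obtain $\Dcal_\lambda$ and $\Fcal_\lambda$ as in (ii).

Assume (ii). Let $W_\Dcal \in \Hall_\Dcal$ be the concave word in the letters $w_x$ with one letter for each stable summand of $\Dcal$, and define $W_\Fcal$ likewise. We partition $W_\Dcal W_\Fcal$ as follows. For each $\lambda$, every stable summand of $\Dcal_\lambda$ or $\Fcal_\lambda$ of slope $\lambda$ forms a subword by itself. The other stable summands of $\Dcal_\lambda$ and $\Fcal_\lambda$, if there are any, form one subword
\[ a_1 \cdots a_r\, b_1 \cdots b_s \]
of total slope $\lambda$, where each $a_i$ has slope less than $\lambda$ and each $b_j$ has slope greater than $\lambda$. In particular $r, s \geq 1$.

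We claim that this subword merges to one letter. Start by merging $a_r$ with $b_1$. At any later stage the word has the form $a_1 \cdots a_i\, v\, b_j \cdots b_s$. If letters remain on both sides of $v$, then $\mu(a_i) < \mu(b_j)$ implies $\mu(a_i) < \mu(v)$ or $\mu(v) < \mu(b_j)$, so another merge is possible. If letters remain only on the left, the total slope forces $\mu(v) > \lambda > \mu(a_i)$. If they remain only on the right, it forces $\mu(v) < \lambda < \mu(b_j)$. This proves the claim. By Lemma \ref{positivity}, the product $W_\Dcal W_\Fcal$ has a nonzero component in $\Hall_\Ecal$, which gives (i).

Finally, (iii) implies (ii) because $\Ecal^\lambda$ is semistable. Conversely, under (ii) the implication just proved applies to each triple $(\Dcal_\lambda, \Ecal^\lambda, \Fcal_\lambda)$ and gives $c_{\Dcal_\lambda,\Fcal_\lambda}^{\Ecal^\lambda} \neq 0$. The remark after Lemma \ref{triangular} then provides the extensions in (iii).
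\end{proof}

\begin{remark}
When $\Ecal$ is semistable, the equivalence of (ii) and (iii) is a result of Hong \cite{Ho1}, recalled at the end of \cite{Ho2}. Theorem \ref{support} adds that in this case a nonempty space of exact sequences always has a nonzero equivariant Euler characteristic.
\end{remark}

\begin{example}
Let $\Dcal$ and $\Fcal$ be stable bundles of degrees $i$ and $j$ with $\mu(\Dcal) < \mu(\Fcal)$. Their automorphism groups are multiplicative groups of division algebras, so every class in $\Hall_\Dcal$ or $\Hall_\Fcal$ is primitive. The whole product is then given by
\[ P_i(\alpha)P_j(\beta) = (-1)^{|\alpha||\beta|}P_j(\beta)P_i(\alpha) + P_{i+j}([\alpha,\beta]),\]
where the first term lies on the split extension and the second on the semistable one. For instance, take $\Dcal = \Ocal$ and $\Fcal = \Ocal(d)$ with $d > 0$, and let $f$ and $g$ be regular functions on $\unr$. The trace of $P_0(f)P_d(g)$ on the Steinberg representation of $G_{2,d}$ is
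\[ f(\nu^{-1/2})\,g(\nu^{1/2}) - f(\nu^{1/2})\,g(\nu^{-1/2}),\]
regardless of $d$. By \cite[Theorem 1.1.2]{BFH}, every bundle whose polygon lies between the semistable one and the split one is an extension of $\Fcal$ by $\Dcal$. Yet all intermediate bundles, such as $\Ocal(1) \oplus \Ocal(3)$ for $d = 4$, contribute zero to the product.
\end{example}

\begin{remark}
The example shows that the Hall algebra does not subsume the classification in \cite{Ho2}, since a nonempty space of extensions can have vanishing Euler characteristics. That classification also covers local fields of equal characteristic. We do not treat them here, as Proposition \ref{cited cohomology} rests on results for $p$-adic fields.
\end{remark}

\end{document}
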